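\documentclass[12pt]{amsart}
\usepackage{amssymb}
\calclayout

\newtheorem{dummy}{anything}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{nonum}{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}
\newtheorem*{question}{Question}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\La}{\Lambda}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\CR}{C^*_{\bR}}
\newcommand{\SxS}{(S^2\times S^2)}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gdim}{g-dim}

\begin{document}

\title[No uniform stabilization bound]{No uniform stabilization bound for $4$-manifolds with a fixed fundamental group}
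\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a torsion-free hyperbolic group $\pi$ such that, for every $r$, there are stably homeomorphic closed topological $4$-manifolds with fundamental group $\pi$ which are still not homotopy equivalent after connected sum with $r$ copies of $S^2\times S^2$. This answers a question of Hambleton. The obstruction comes from stably free modules over the full group $C^*$-algebra.
\end{abstract}
\maketitle

\section{Introduction}

Wall \cite{Wall} proved that closed, simply connected, smooth $4$-manifolds with isomorphic intersection forms become diffeomorphic after connected sum with enough copies of $S^2\times S^2$. Kreck's modified surgery \cite{Kreck} reduces this stable classification, for any fundamental group, to bordism theory. To recover information about the manifolds themselves, one needs to know how many copies are required.

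Write $M_r=M\# r\SxS$. We call closed topological $4$-manifolds $M$ and $N$ \emph{stably homeomorphic} if $M_t$ is homeomorphic to $N_t$ for some $t$. In particular, they have the same Euler characteristic. The model result on the size of $t$ is the following.

\begin{nonum}[Hambleton and Kreck {\cite[Theorem B]{HK}}]
If $M$ and $N$ are stably homeomorphic, closed, oriented $4$-manifolds with finite fundamental group, then $M_1$ is homeomorphic to $N_1$.
\end{nonum}

Crowley and Sixt \cite{CS} obtained a bound in terms of the Hirsch length for polycyclic-by-finite groups (see also Khan \cite{Khan}). For groups of type $F$ satisfying certain assembly conditions (W-AA), Hambleton \cite{Ham} showed that homotopy equivalent spin manifolds are $s$-cobordant after $\mathfrak{sr}(\pi)$ stabilizations, where the integer $\mathfrak{sr}(\pi)$ depends only on the group. He asked whether a bound of this kind always exists.

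\begin{question}[{\cite[\S 1]{Ham}}]
Given a finitely presented group $\pi$, does some fixed number of stabilizations suffice for all stably homeomorphic pairs with fundamental group $\pi$?
\end{question}

The answer is no, even if we ask only for a homotopy equivalence.

\begin{thma}
There is a torsion-free word hyperbolic group $\pi$, with $\gdim(\pi)=2$, which has the following property. For every $r\geq 0$ there are closed, spin, topological $4$-manifolds $M$ and $N$ with fundamental group $\pi$ which are stably homeomorphic, while $M\# r\SxS$ and $N\# r\SxS$ are not homotopy equivalent. There are also non-spin pairs with these properties in which $M$ is smooth.
\end{thma}

\begin{remark}
It follows that there is no uniform bound for $s$-cobordism either. By stabilizing our pairs we also see that, for this one group, every non-negative integer is the exact number of stabilizations needed by some pair. The group satisfies (W-AA) by \cite{BLR,BL}, and $\mathfrak{sr}(\pi)=0$ since it is $2$-dimensional. So the hypothesis of homotopy equivalence in \cite[Theorem A]{Ham} cannot be weakened to stable homeomorphism in the topological category, whatever bound is used in place of $\mathfrak{sr}(\pi)$.
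\end{remark}

Stably diffeomorphic $4$-manifolds which are not homotopy equivalent were first found by Kreck and Schafer \cite{KS}. Hofmann and Nicholson \cite{HN} recently gave an infinite family with a fixed fundamental group, whose members become diffeomorphic after one stabilization. Nicholson \cite{Nich} showed that cancellation for $2$-complexes can fail arbitrarily far above the minimal Euler characteristic; there the group varies, and again one stabilization suffices.

We use the real full group $C^*$-algebra $\CR(\pi)$, which is the closure of $\bR[\pi]$ in $C^*(\pi)$. The \emph{excess} $\ex(P)$ of a finitely generated stably free $\CR(\pi)$-module $P$ is its minimal number of generators minus its rank. The next result applies to every fundamental group.

\begin{thmb}
For each finitely presented group $\pi$ there is a constant $c(\pi)$ with the following property. Given a finitely generated stably free $\CR(\pi)$-module $P$, there are stably homeomorphic, closed, spin $4$-manifolds $M$ and $N$ with fundamental group $\pi$, such that $M_r\simeq N_r$ implies
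$$r\geq \ex(P)-c(\pi).$$
There is also a non-spin pair with these properties in which $M$ is smooth.
\end{thmb}

Theorem A follows at once from Theorem B and the following result, which takes most of the work.

\begin{thmc}
There is a torsion-free word hyperbolic group $\pi$, with $\gdim(\pi)=2$, such that $\CR(\pi)$ has stably free modules of arbitrarily large excess.
\end{thmc}

In Theorem B, the module $P$ appears as a negative definite part of the intersection form of $N$. Splitting a twisted intersection form into its positive and negative parts goes back to Lusztig \cite{Lus}. For Theorem C, we detect stably free modules by vector bundles, following Swan \cite{Swan}. We need families of representations of a \emph{single} finitely presented group, parametrized by spheres whose dimension is much larger than that of the representations, and we need bundles over these spheres to come from modules over $\CR(\pi)$. We first solve this problem for a finitely presented $C^*$-algebra. Group relations cannot impose the relations of that algebra in every unitary representation. We arrange that the part of a representation where they fail is small, in a precise sense, and can be repaired at small cost.

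\begin{remark}
The manifolds $N$ are constructed using Freedman's theory. We do not know whether Theorem A holds with both manifolds smooth.
\end{remark}

\tableofcontents

\section{Frames and stably free modules}\label{sec:frames}

Our modules are right modules, and $\La=\bZ[\pi]$. All $C^*$-algebras are real and unital, and $C(S^q)$ denotes the real-valued continuous functions on the sphere. Representations are unital $*$-representations on complex Hilbert spaces. Thus the representations of $\CR(\pi)$ are the unitary representations of $\pi$.

\begin{definition}
A \emph{frame of size $t$ and corank $\nu$} over a $C^*$-algebra $A$ is a $(t+\nu)\times t$ matrix $b$ such that $b^*b$ is invertible. We set $P(b)=\ker b^*\subseteq A^{t+\nu}$. The standard frame is $\iota=\binom{I}{0}$.
\end{definition}

We have $P(b)\oplus A^t\cong A^{t+\nu}$, and every finitely generated stably free module of rank $\nu$ is of this form.

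\begin{lemma}\label{lem:frames}
Let $A$ be a $C^*$-algebra.
\begin{enumerate}
\item A matrix $b$ over $A$ is injective in every representation if and only if $b^*b$ is invertible.
\item Any matrix sufficiently close to a frame $b$ is a frame, with module isomorphic to $P(b)$.
\item Let $b$ be a frame, and let $\Phi$ be an $\ell\times(t+\nu)$ matrix which is injective on $\ker b^*$ in every representation. Then $P(b)$ is isomorphic to a direct summand of $A^\ell$.
\item If a unital $*$-homomorphism $A\to A'$ has a \emph{section}, by which we mean a right inverse $\sigma$ that is a possibly non-unital $*$-homomorphism, then every frame over $A'$ is the image of a frame over $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $b^*b$ is not invertible, then some state of the complexified matrix algebra vanishes on it, and the GNS construction gives a non-zero vector in the kernel of $b$. This proves (1). The projection $1-b(b^*b)^{-1}b^*$ onto $P(b)$ depends continuously on $b$, which gives (2). In (3), the matrix $\binom{b^*}{\Phi}$ has a left inverse by (1), so $\Phi|_{P(b)}$ is split injective. In (4), a frame $\beta$ lifts to $\sigma(\beta)+(1-\sigma(1))\iota$.
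\end{proof}

The next lemma lets us return from $\CR(\pi)$ to the integral group ring.

\begin{lemma}\label{lem:integral}
Every finitely generated stably free $\CR(\pi)$-module is isomorphic to $P(b)$ for a frame $b$ with entries in $\La$, such that $b^*b=I+x^*x$ for some rectangular matrix $x$ over $\La$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:frames}(2), we may start with a frame $b$ over $\bQ[\pi]$. Choose a rational $\varepsilon>0$ with $b^*b\geq 3\varepsilon I$. A hermitian matrix over $\bR[\pi]$ which is positive in every unitary representation becomes a sum of hermitian squares after adding any positive multiple of $I$ (see \cite[Theorem 1]{Oz}). Hence $b^*b=2\varepsilon I+y^*y$ for some matrix $y$ over $\bR[\pi]$.

Replace $y$ by a nearby rational matrix with the same support. Then $b^*b=\varepsilon I+y^*y+a$, where $a$ is rational and hermitian, and the sum of the absolute values of the coefficients of $a-\varepsilon I$ is as small as we like. Such an $a$ is a non-negative rational combination of matrices $u^*u$, where $u$ is a row $e_i$ or $e_i\pm ge_j$, with $g\in\pi$. Positive rationals are sums of rational squares, so $b^*b=\varepsilon I+x^*x$ with $x$ over $\bQ[\pi]$.

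Multiply $b$ and $x$ by a common denominator for $b$, $x$ and $\varepsilon$. This replaces $\varepsilon$ by a positive integer. We reduce that integer to $1$ by adjoining copies of $I$ to $x$.
\end{proof}

\section{Splitting off hyperbolic summands}\label{sec:split}

We cannot assume that topological surgery works for our groups; indeed, a counterexample to disc embedding has been announced \cite{OAI}. We therefore move the problem into simply connected submanifolds, as Krushkal and Lee \cite{KL} did for certain forms over free groups. The cost will be connected sums with a manifold which we can choose to be positive definite.

We use one case of \cite[Theorem 10.3]{FQ} (see also \cite{PRT}): \emph{if $Z$ is a compact, simply connected, oriented $4$-manifold, then any hyperbolic plane in $H_2(Z;\bZ)$ is carried by the last summand of a topological decomposition $Z\cong Z'\#\SxS$.} We write $s_Y$ for the equivariant intersection form on $\pi_2(Y)$, taken to be linear in the second variable.

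\begin{proposition}\label{prop:split}
Let $E$ be a compact, smooth, oriented, simply connected $4$-manifold, containing two embedded spheres which meet transversely in exactly one point. Let $Y$ be a compact, connected, smooth, oriented $4$-manifold, and suppose that $v_i,v_i'\in\pi_2(Y)$, for $1\leq i\leq t$, satisfy
$$s_Y(v_i,v_j)=s_Y(v_i',v_j')=0,\qquad s_Y(v_i,v_j')=\delta_{ij}.$$
Then for some $\ell\geq0$ there is a homeomorphism $Y\#\ell E\cong N\# t\SxS$, in which the last $t$ summands carry the submodule spanned by the $v_i$ and $v_i'$.
\end{proposition}

\begin{proof}
We first describe a local move. At a transverse double point of a family of immersed discs, the two sheets meet the boundary of a small ball in a Hopf link. Removing from $E$ a small ball about the common point of its two spheres leaves two disjoint embedded discs, which are also bounded by a Hopf link. The unoriented Hopf link is amphichiral, so we can form the oriented connected sum with $E$ at the double point, with the two links matching. This \emph{resolves} the double point, whatever its sign. It changes nothing outside the ball, and preserves $\pi=\pi_1(Y)$. We continue to write $Y$ for the result of such moves.

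\smallskip\noindent
(i) Represent the $2t$ classes by generically immersed spheres, with union $\Sigma$. The kernel of $\pi_1(Y-\Sigma)\to\pi$ is generated by conjugates of meridians, and is the fundamental group of the complement of the lifted spheres in the universal cover. Each lifted sphere has an algebraic dual which has intersection number zero with all the others, so this kernel is perfect. Choose one meridian for each sphere. These meridians then lie in the normal closure of finitely many commutators of conjugates of meridians. A finger move kills such a commutator (Casson \cite{Cas}). After finitely many finger moves, we have $\pi_1(Y-\Sigma)=\pi$.

\smallskip\noindent
(ii) The intersections between different spheres can be paired by null-homotopic Whitney circles, except for one point of $v_i\cap v_i'$ for each $i$. The same holds for the self-intersections with non-trivial group element. Indeed, $Y$ is oriented, so $s_Y(v,v)=\mu(v)+\overline{\mu(v)}+e$ with $e\in\bZ$, and $s_Y(v,v)=0$ forces the self-intersection invariant $\mu(v)$ to vanish at all non-trivial elements.

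By (i), the Whitney circles bound immersed discs with interiors in $Y-\Sigma$, and the chosen meridians bound immersed discs in $Y-\Sigma$. Resolve all the double points of this family of discs. The discs are now disjointly embedded. We make no claim about their framings.

\smallskip\noindent
(iii) A regular neighbourhood of a Whitney disc is a ball. It meets $\Sigma$ in two discs, whose boundaries have linking number zero. This link is link-homotopically trivial \cite{Mil}, so its components bound \emph{disjoint} immersed discs in the ball. Substitute these for the original two discs.

The homotopy classes of the spheres are unchanged, and the new double points are self-intersections with trivial group element. Thus $\Sigma$ now has $t$ components $\Sigma_i=v_i\cup v_i'$, and each map $\pi_1(\Sigma_i)\to\pi$ is trivial. The meridians still bound discs in the complement, so we still have $\pi_1(Y-\Sigma)=\pi$.

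\smallskip\noindent
(iv) Take disjoint regular neighbourhoods of the $\Sigma_i$. Their fundamental groups are generated by finitely many disjoint loops on their boundaries. By (iii), these loops bound immersed discs in the exterior of $\Sigma$. Resolve all double points, and add thickenings of the resulting embedded discs to the neighbourhoods. We obtain disjoint, compact, simply connected submanifolds $Z_i\supset\Sigma_i$. Since $Z_i$ lifts to the universal cover, the spheres $v_i$ and $v_i'$ span a hyperbolic plane in $H_2(Z_i;\bZ)$. Now split off $S^2\times S^2$ from each $Z_i$.
\end{proof}

\section{A lower bound for the number of stabilizations}\label{sec:lower}

Let $X_\pi$ be a closed, smooth, spin $4$-manifold with fundamental group $\pi$ and signature zero, such as the boundary of a regular neighbourhood of a finite $2$-complex in $\bR^5$. Let $c=c(\pi)$ be the number of $2$-cells in a CW structure on $X_\pi$.

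Let $E$ be Freedman's positive definite $E_8$-manifold in the spin case, and $3\bC P^2$ in the non-spin case. In both cases $H_2(E;\bZ)$ contains classes $\alpha$ and $\alpha'$ with $\alpha\cdot\alpha=\alpha'\cdot\alpha'=2$ and $\alpha\cdot\alpha'=1$. Proposition \ref{prop:split} applies directly to $3\bC P^2$. The $E_8$-manifold is the union of a smooth plumbing and a contractible manifold. In that case we apply the proposition with plumbings in place of all copies of $E$, and then restore the contractible pieces. This does not affect the fundamental group or the intersection form.

\begin{proof}[The proof of Theorem B]
Write $P=P(b)$ as in Lemma \ref{lem:integral}, where $b$ has size $t\geq1$ and corank $\nu$, and $x$ has $m$ rows. Let
$$Y=X_\pi\#(t+m)E\#(t+\nu)\SxS .$$
Let $V_0\subseteq\pi_2(Y)$ be the free $\La$-module carried by the simply connected summands. Write $\alpha_i,\alpha_i'$ for the chosen classes in the $i$th copy of $E$, and $f_j$ for a class of square $-2$ in the $j$th copy of $S^2\times S^2$. For $1\leq i\leq t$, set
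$$v_i=\alpha_i+\sum_j\alpha_{t+j}\,x_{ji}+\sum_jf_j\,b_{ji},\qquad v_i'=\alpha_i'-v_i .$$
The Gram matrix of the $v_i$ is $2I+2x^*x-2b^*b=0$, and $s_Y(v_i,\alpha_j')=\delta_{ij}$. Hence the $v_i,v_i'$ form a hyperbolic base. Proposition \ref{prop:split} gives
$$Y\#\ell E\cong N\# t\SxS.$$
Define $M=X_\pi\#(t+m+\ell)E\#\nu\SxS$. Then $M_t\cong N_t$. Both manifolds have fundamental group $\pi$. They are spin when $E$ is spin, and $M$ is smooth when $E$ is smooth.

Let $V$ be the orthogonal complement of the hyperbolic base in $V_0$. It is a projective module, and a submodule of $\pi_2(N)$. Let $\cH$ be a unitary representation of $\pi$, so that $V_0\otimes_\La\cH$ carries a hermitian form. If $\xi\in\cH^{t+\nu}$ and $b^*\xi=0$, then $f\xi:=\sum_j f_j\otimes\xi_j$ is orthogonal to the hyperbolic base. Therefore
\begin{equation}\label{eq:neg}
f\xi\in V\otimes_\La\cH,\qquad \langle f\xi,f\xi\rangle=-2\|\xi\|^2 .
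\end{equation}

Suppose that $g\colon N_r\to M_r$ is a homotopy equivalence. It preserves orientation, since the two signatures are equal and positive. Identify $\pi_1(M_r)$ with $\pi$ by means of $g$. Then $g_*$ maps $V$ isometrically to $\pi_2(M_r)$, which is the orthogonal sum of $\pi_2(X_\pi)$, a free module with a positive definite integer matrix $Q$, and the hyperbolic form on $\La^{\nu+r}\oplus\La^{\nu+r}$.

Since $V$ is projective, the component $V\to\pi_2(X_\pi)=H_2(X_\pi;\La)$ lifts to a map $\Phi_0\colon V\to\La^c$ with values in the cellular cycles. Its Poincar\'e dual lifts to a map $\Psi\colon V\to\La^c$ with values in the cellular cocycles. Let $\Phi_+$, $\Phi_1$ and $\Phi_2$ be the other components. For $y,y'\in V$ we have
\begin{align*}
s_N(y,y')={}&\Psi(y)^*\Phi_0(y')+\Phi_+(y)^*Q\,\Phi_+(y')\\
&+\Phi_1(y)^*\Phi_2(y')+\Phi_2(y)^*\Phi_1(y').
\end{align*}
Hence, in every unitary representation, the form on $V\otimes_\La\cH$ is non-negative on the kernel of $(\Phi_0,\Phi_1)\colon V\to\La^{c+\nu+r}$.

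Extend $(\Phi_0,\Phi_1)$ to $V_0$ by orthogonal projection, and compose with $f$. By \eqref{eq:neg}, the resulting matrix is injective on $\ker b^*$ in every unitary representation. By Lemma \ref{lem:frames}(3), the module $P$ is generated by $c+\nu+r$ elements. Thus $\ex(P)\leq c+r$.
\end{proof}

\section{Large spheres in a finitely presented $C^*$-algebra}\label{sec:algebra}

For an integer $w\geq1$, put
\begin{equation}\label{eq:kq}
k=2w,\qquad q=\binom{w+2}{3}-1 .
\end{equation}
The important point is that $q/k^2\to\infty$.

\begin{proposition}\label{prop:algebra}
There is a $C^*$-algebra $B$, universal for $11$ contractions subject to finitely many $*$-polynomial relations over $\bQ$, such that for every $w$ there is a unital $*$-homomorphism $\ev\colon B\to\Mat_{k^2}(C(S^q))$ which has a section.
\end{proposition}

The difficulty is to make about $k^3/48$ matrix entries commute using a number of relations which is independent of $k$. We use an operator form of the classical fact that a hermitian analytic matrix function which commutes with its derivative has commuting values (see \cite{HMS} for the history of this subject).

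\begin{lemma}\label{lem:commute}
Let $x(s)=\sum_{i=0}^m x_is^i$ be a polynomial whose coefficients are bounded self-adjoint operators. If $[x(s),x(s+1)]=0$ for all real $s$, or $[x(s),\frac{d}{ds}x(s)]=0$ for all real $s$, then the $x_i$ commute.
\end{lemma}

\begin{proof}
Either hypothesis has the form $\sum_{i<j}[x_i,x_j]\,p_{ij}(s)=0$, where the scalar polynomial $p_{ij}$ has degree exactly $i+j-1$. Let $i<m$, and suppose that $x_m$ commutes with $x_j$ for all $j>i$. The coefficient of $s^{i+m-1}$ expresses $[x_i,x_m]$ as a linear combination of commutators of such $x_j$. Hence $[x_m,[x_m,x_i]]=0$, and for $a=\sqrt{-1}\,x_m$ and real $\theta$ we have
$$e^{\theta a}x_ie^{-\theta a}=x_i+\theta[a,x_i].$$
The left side is bounded in $\theta$, so $[x_m,x_i]=0$. By descending induction on $i$, the element $x_m$ commutes with every coefficient. The terms with $j=m$ now drop out, and we finish by induction on $m$.
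\end{proof}

The generators of $B$ are $h,D,T,F,J,Z,U,X,Q,W_1,W_2$. We write $\Pi=1-TT^*$, and a prime denotes conjugation by $F$, so that $T'=FTF$. There are four groups of relations. The first says that $h$ is central, that $h$, $D$ and $F$ are self-adjoint, and that
\begin{equation}\label{eq:R1}
\begin{gathered}
TT^*T=T,\qquad DT=T(D+h),\qquad D\Pi=0,\\
(D+h-1)(1-T^*T)=0,\\
F^2=1,\qquad [T,T']=[T^*,T']=0,\qquad F\Pi\Pi'=\Pi\Pi'.
\end{gathered}
\end{equation}
The second will determine three constant matrices:
\begin{equation}\label{eq:R2}
\begin{gathered}
J=J^*,\qquad JT=JT^*T,\qquad \Pi J\Pi=h\Pi,\\
ZT=T^2Z,\qquad Z\Pi=\Pi,\\
UT=\tfrac12(T-1)UT^*T,\qquad U\Pi=h\Pi .
\end{gathered}
\end{equation}
The third is linear in $X$:
\begin{equation}\label{eq:R3}
\begin{gathered}
D'X=XD,\qquad XJ=FXJ,\qquad J'X=J'XF,\\
X=FX^*F,\qquad (1-Z^*Z)U^*X=0 .
\end{gathered}
\end{equation}
The last is quadratic in $X$:
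\begin{equation}\label{eq:R4}
\begin{gathered}
T^*X^2-X^2T'=DW_1-W_1D',\\
X^2-Q=DW_2-W_2D',\qquad DQ=QD',\qquad JJ'QJJ'=h^4JJ'.
\end{gathered}
\end{equation}

\begin{proof}[The proof of Proposition \ref{prop:algebra}]
We analyse the relations in order.

\smallskip\noindent
(i) \emph{The matrix algebra.} Consider a non-zero representation $\cH$ in which $h$ is a non-zero scalar. From $DT^i=T^i(D+ih)$ we get $i|h|\,\|T^i\|\leq2\|T^i\|$, so $T$ is nilpotent. Hence $1=\sum_iT^i\Pi T^{*i}$, and $\cH$ is the orthogonal sum of the spaces $\cH_i=T^i\Pi\cH$, on which $D=ih$. By the second line of \eqref{eq:R1}, $T$ is isometric on $\cH_i$ unless $ih=1-h$. As $T$ is nilpotent and $\cH_0\neq0$, this happens for some $i\geq0$, and then $\cH_{i+1}=0$. So $1/h$ is a positive integer, and $T$ is a multiple of the truncated shift of length $1/h$.

In particular, $1/k$ is not an accumulation point of the spectrum of $h$ in $B$. Let $1_k\in B$ be the corresponding central spectral projection. In $1_kB$ we have $h=1/k$, and $T$ and $T'$ generate commuting copies of $\Mat_k(\bR)$. Thus
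$$1_kB=\Mat_k(\bR)\otimes\Mat_k(\bR)\otimes B_k$$
for a $C^*$-algebra $B_k$. On the first factor, with base $e_0,\dots,e_{k-1}$, we have $Te_i=e_{i+1}$ and $De_i=ihe_i$, where $e_i=0$ for $i\geq k$. The last line of \eqref{eq:R1} shows that $F$ is the flip of the two matrix factors.

\smallskip\noindent
(ii) \emph{The constants.} The relations \eqref{eq:R2} determine $J$, $Z$ and $U$ recursively, and show that they lie in the first factor. Every entry of $J$ is $h$, and
$$Ze_i=e_{2i},\qquad Ue_i=h\,2^{-i}(T-1)^ie_0 .$$
Thus $Z^*Z$ is the projection onto the span of $e_0,\dots,e_{w-1}$, and the $i$th coordinate of $U^*f$ is a non-zero multiple of the $i$th finite difference of $f$ at $0$. So $(1-Z^*Z)U^*f=0$ exactly when $f$ is the restriction to $\{0,\dots,k-1\}$ of a polynomial of degree less than $w$.

\smallskip\noindent
(iii) \emph{The polynomial.} The relation $D'X=XD$ says that the only non-zero entries of $X$ lie in a row $(a,b)$ and a column $(b,c)$. Call them $x_{abc}\in B_k$. The entry of $XJ$ in row $(a,b)$ and column $(b',c)$ is $hx_{abc}$, so $XJ=FXJ$ says that $x_{abc}=x_{bac}$. Similarly $J'X=J'XF$ says that $x_{abc}=x_{acb}$, and $X=FX^*F$ says that $x_{abc}^*=x_{cba}$. By (ii), the last relation in \eqref{eq:R3} says that $x_{abc}$ is a polynomial of degree less than $w$ in $a$.

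Let $\cP$ be the space of real symmetric polynomials in three variables, of degree less than $w$ in each. It has dimension $q+1$. We have shown that \eqref{eq:R3} holds exactly when $x_{abc}=x(a,b,c)$ for an element $x\in\cP\otimes B_k$ with self-adjoint coefficients.

\smallskip\noindent
(iv) \emph{Commutativity.} The entry of $X^2$ in row $(a,b)$ and column $(c,e)$ is $x_{abc}x_{bce}$. The operation $W\mapsto DW-WD'$ multiplies the entry in this position by $(a-e)h$. Taking $e=a$ in the first relation of \eqref{eq:R4}, we get
$$[x(a+1,b,c),\,x(a,b,c)]=0\qquad(0\leq a\leq k-2,\quad 0\leq b,c\leq k-1).$$
The left side has degree at most $2w-2=k-2$ in each variable, so it vanishes identically. By Lemma \ref{lem:commute}, the polynomial $x$ commutes with its first partial derivative at every point of $\bR^3$. By symmetry, it commutes with all its directional derivatives. Applying the lemma along each line, we see that any two values of $x$ commute.

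The other relations in \eqref{eq:R4} say that $Q$ is the part of $X^2$ with $e=a$, and that $\sum_{a,b,c}x_{abc}^2=h^2$. Give $\cP$ the norm defined by this sum of squares, and let $S^q\subset\cP$ be the sphere of radius $h$. The coordinates of $x$ define a unital $*$-homomorphism $C(S^q)\to B_k$, and hence a $*$-homomorphism
$$\sigma\colon\Mat_{k^2}(C(S^q))\to1_kB\subseteq B .$$

\smallskip\noindent
(v) \emph{Evaluation.} Given a point $x\in S^q$, define real $k^2\times k^2$ matrices $h,D,T,F,J,Z,U,X,Q$ by the descriptions above. The left sides of the equations for $W_1$ and $W_2$ vanish in the positions $e=a$. We solve them by dividing the other entries by $(a-e)h$, and putting zeros in these positions. All the relations then hold.

These matrices are contractions. This is clear for $h,D,T,F,J$ and $Z$. In the Hilbert--Schmidt norm we have $\|U\|\leq h\sqrt k$, $\|X\|=h$, $\|Q\|\leq h^2$ and $\|W_i\|\leq2h\leq1$. The matrices depend continuously on $x$, so they define $\ev$. By construction, $\ev\circ\,\sigma$ is the identity.
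\end{proof}

\section{From the algebra to a group}\label{sec:group}

The purpose of this section is to prove the following statement. We keep the notation \eqref{eq:kq}.

\begin{proposition}\label{prop:group}
There are a finitely presented group $\Gamma$ and an integer $n$ with the following property. Let $w\geq1$ and $d=6nk^2$. Let $\beta$ be a frame over $A=\Mat_d(C(S^q))$, of corank $\nu$, whose size $t$ is divisible by $120$. Then there are a frame $b$ over $\CR(\Gamma)$, of corank $\nu+t/10$, and a unital $*$-homomorphism $\rho\colon\CR(\Gamma)\to A$, such that
$$P(\rho(b))\cong P(\beta)\oplus A^{t/10}.$$
\end{proposition}

Corank $\nu+t$ would be of no use, since $P(\beta)\oplus A^t$ is free. All we need is to improve on this by a constant factor.

\medskip
We begin by expressing $B$ in terms of a group generated by finite perfect groups. Let $K\subset SO_6(\bZ)$ be the group of signed permutation matrices with an even permutation and an even number of minus signs. It is perfect, contains $-I$, and acts absolutely irreducibly on $\bQ^6$. Let
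$$G=K_0*K_1*\dots*K_{11}$$
be a free product of copies of $K$, and let $\zeta\in K_0$ be the element $-I$. The elements $e^\mu_{ab}=\frac{6}{|K|}\sum_{g\in K_\mu}g_{ab}\,g$ of $\bQ[G]$ are matrix units for the defining representation of $K_\mu$. Put
$$y_\mu=e^0_{11}\,e^\mu_{13}\,e^0_{31}\qquad(1\leq\mu\leq11).$$
Let $\cF\subset\bQ[G]$ be the finite set consisting of $1-\sum_ae^0_{aa}$ and the relators of $B$, evaluated at $y_1,\dots,y_{11}$ with $e^0_{11}$ as the unit. Let $B_1$ be the quotient of $\CR(G)$ by the closed ideal generated by $\cF$. We call the representations of $B_1$ \emph{admissible} representations of $G$. In each of them, $\zeta$ acts as $-1$.

\begin{lemma}\label{lem:B1}
For every $w$, there is a unital $*$-homomorphism $B_1\to\Mat_{6k^2}(C(S^q))$ which has a section.
\end{lemma}

\begin{proof}
In $B_1$, the $e^0_{ab}$ form a full system of matrix units, and the $y_\mu$ are contractions satisfying the relations of $B$. This gives a unital $*$-homomorphism $\Mat_6(B)\to B_1$.

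Let $y\in\Mat_{k^2}(C(S^q))$ be the image under $\ev$ of the $\mu$th generator of $B$, and form the orthogonal $6\times6$ block matrix
$$O_\mu=\begin{pmatrix}y&-(1-yy^*)^{1/2}\\(1-y^*y)^{1/2}&y^*\end{pmatrix}\oplus I_4 .$$
Let $K_0$ act by its defining representation on the blocks, and let $K_\mu$ act by the conjugate of this representation by $O_\mu$. Since $O_\mu$ is the identity on the third block, $y_\mu$ acts as $y$ on the first block. We obtain a map $B_1\to\Mat_{6k^2}(C(S^q))$, whose composite with $\Mat_6(B)\to B_1$ is $\Mat_6(\ev)$. This composite has a section.
\end{proof}

Next we turn the linear relations $\cF$ into group relations. Our device for encoding a sum of unitaries as a matrix entry is familiar from quantum computation \cite{CW}. Compare also the use of group presentations to encode operator relations in \cite{Slo}.

Multiply each $f\in\cF$ by an even common denominator, and write $\zeta g$ in place of $-g$. It becomes a sum of an even number of group elements. Choose $n=2^s$ larger than all these numbers, with $s$ divisible by $240$, and let $\bF=\bF_2^s$. Adding copies of $1+\zeta$, we obtain a sum $\hat f=\sum_{j\in\bF}g_{f,j}$ of exactly $n$ elements of $G$. In any unitary representation where $\zeta=-1$, the operator $\hat f$ is a positive multiple of $f$, and has norm less than $n$.

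Index the standard base of $\bR^n$ by $\bF$. For $i\in\bF$, define $\tau_ie_j=e_{i+j}$ and $\chi_ie_j=(-1)^{i\cdot j}e_j$. The group $\{\pm\tau_i\chi_j\}$ acts absolutely irreducibly, so its normalizer $L$ in $O(n)$ is finite. The group $L$ contains the Hadamard matrix $H=n^{-1/2}((-1)^{i\cdot j})$, which is an involution, and the permutation matrices of the linear automorphisms of $\bF$.

For $g\in G$, let $g^{(j)}$ denote the copy of $g$ in the $j$th factor of $G^n=\prod_{j\in\bF}G$, and let $\Delta(g)=\prod_jg^{(j)}$.

\begin{definition}\label{def:Gamma}
The group $\Gamma$ is the quotient of $L*G^n$ by the following relations.
\begin{enumerate}
\item Each signed permutation matrix in $L$ acts on $G^n$, by conjugation, through its underlying permutation of the factors.
\item $\Delta(G)$ commutes with $L$, and $\Delta(\zeta)=-I\in L$.
\item For each $f\in\cF$, the element $\zeta^{(0)}$ commutes with $\omega_f\zeta^{(0)}\omega_f^{-1}$, where $\omega_f=H\bigl(\prod_jg_{f,j}^{(j)}\bigr)H$.
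\end{enumerate}
\end{definition}

It is enough to impose these relations on generators, so $\Gamma$ is finitely presented.

Given a unitary representation $\sigma$ of $G$ on $\cH_0$, let $L$ act on the first factor of $\bR^n\otimes\cH_0$. Let $g^{(j)}$ act by $\sigma(g)$ on the summand $e_j\otimes\cH_0$, and trivially on the other summands.

\begin{lemma}\label{lem:standard}
This action defines a representation of $\Gamma$ if and only if $\sigma$ is admissible.
\end{lemma}

\begin{proof}
Relations (1) and (2) hold exactly when $\sigma(\zeta)=-1$, so assume this. Then $\zeta^{(0)}=1-2p$, where $p$ is the projection onto $e_0\otimes\cH_0$. On this summand, $p\,\omega_fp=\sigma(\hat f)/n$. Hence the product of the projections $p$ and $\omega_fp\,\omega_f^{-1}$ has norm $\|\sigma(\hat f)\|/n<1$. So they commute exactly when their product is zero, that is, when $\sigma(f)=0$.
\end{proof}

We call these representations of $\Gamma$ \emph{standard}. Let $E_{ij}\in\bR[L]$ be the matrix units for the defining representation of $L$, and let $z=\sum_iE_{ii}$. The first of our two main lemmas locates a standard subrepresentation inside any representation.

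\begin{lemma}\label{lem:rigid}
Let $\cH$ be a unitary representation of $\Gamma$. Let $\cH_0$ be the space of vectors in $E_{00}\cH$ which are fixed by $G^{(j)}$ for all $j\neq0$. Then $\cH_{st}=\bigoplus_iE_{i0}\cH_0$ is a standard subrepresentation.
\end{lemma}

\begin{proof}
Let $\xi\in\cH_0$ and $g\in G$. Then $g^{(0)}\xi=\Delta(g)\xi$. The left side is fixed by $G^{(j)}$ for $j\neq0$, and the right side lies in $E_{00}\cH$ by relation (2). So $\Delta$ defines a representation $\sigma$ of $G$ on $\cH_0$.

By relation (1), the vector $E_{i0}\xi=\tau_i\xi$ is fixed by $G^{(j)}$ for $j\neq i$. Therefore
$$g^{(i)}E_{i0}\xi=\Delta(g)E_{i0}\xi=E_{i0}\,\sigma(g)\xi.$$
Thus $\cH_{st}\cong\bR^n\otimes\cH_0$ is invariant, and has the form considered in Lemma \ref{lem:standard}.
\end{proof}

The second lemma shows that $12$ equations are enough to force $120$ vectors of $z\cH$ into $\cH_{st}$.

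\begin{lemma}\label{lem:small}
There is a $12\times120$ matrix $R$ over $\bR[\Gamma]$ which vanishes in every standard representation, and has the following property. If $\cH$ is any unitary representation and $\xi\in\cH^{120}$ satisfies $R\xi=0$, then $z\xi_l\in\cH_{st}$ for all $l$.
\end{lemma}

\begin{proof}
The prime $241$ divides $n-1$. Regarding $\bF$ as a field, we obtain a cyclic group $\Omega\subset L$ of order $241$, consisting of linear permutations which act freely on $\bF-\{0\}$. For $0\leq\mu\leq11$, consider the finite group
$$K_\mu^{n-1}\rtimes\Omega,\qquad K_\mu^{n-1}=\prod_{j\neq0}K_\mu^{(j)}.$$
It maps to $\Gamma$ by relation (1). In its real group algebra, let $p_\Omega$ be the averaging projection for $\Omega$, and let $1-\delta_\mu$ be the averaging projection for $K_\mu^{n-1}$.

We claim that, in every complex irreducible representation $\theta$ of this group, the rank of the projection $\delta_\mu p_\Omega$ is at most $\frac2{241}\dim\theta$. If $K_\mu^{n-1}$ acts trivially, then $\delta_\mu=0$. If $\theta$ is induced from $K_\mu^{n-1}$, then $p_\Omega$ has rank $\frac1{241}\dim\theta$. Otherwise, by Clifford theory, the restriction of $\theta$ to $K_\mu^{n-1}$ is irreducible, non-trivial and $\Omega$-invariant. It is then the $241$st tensor power of an irreducible representation of dimension $u$, where $u\geq2$ because $K$ is perfect. Each non-trivial element of $\Omega$ permutes the tensor factors cyclically, up to a scalar, so its trace has absolute value $u$. The rank of $p_\Omega$ is therefore at most $\frac1{241}(u^{241}+240u)\leq\frac2{241}u^{241}$. This proves the claim.

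Since $\frac{2}{241}<\frac1{120}$, the real group algebra contains partial isometries $u_{\mu,1},\dots,u_{\mu,120}$ with orthogonal ranges, such that $u_{\mu,l}^*u_{\mu,l}=\delta_\mu p_\Omega$. Define
$$R_{\mu,l}=\sum_{i\in\bF}\tau_i\,u_{\mu,l}\,E_{0i}.$$

Let $p_0\in\bR[L]$ be the projection onto the vectors which are fixed by every $\chi_i$ and negated by $-I\in L$. It commutes with $\Omega$, and with $G^n$ by relation (1), so it commutes with each $u_{\mu,l}$. The projections $\tau_ip_0\tau_i^{-1}$ are mutually orthogonal, and $p_0E_{0i}=p_\Omega E_{0i}=E_{0i}$. It follows that
$$\|R\xi\|^2=\sum_{\mu,\,l,\,i}\|\delta_\mu E_{0i}\,\xi_l\|^2 .$$
The right side is zero in a standard representation. In general, if it is zero, then each $E_{0i}\xi_l$ is fixed by all the $K_\mu^{(j)}$ with $j\neq0$, and so lies in $\cH_0$. Then $z\xi_l=\sum_iE_{i0}E_{0i}\xi_l$ lies in $\cH_{st}$.
\end{proof}

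\begin{proof}[The proof of Proposition \ref{prop:group}]
The map in Lemma \ref{lem:B1} is a continuous family of admissible orthogonal representations of $G$. The associated standard representations of $\Gamma$ define $\rho\colon\CR(\Gamma)\to A$.

The induced map $\Mat_n(B_1)\to A$ has a section, so $\beta$ lifts to a frame over $\Mat_n(B_1)$. Approximate this lift by a matrix $\beta_1$ with entries in $\Mat_n(\bR[G])$. By Lemma \ref{lem:frames}, we may assume that $\beta_1$ is injective in every admissible representation, and that its image $\bar\beta_1$ over $A$ has $P(\bar\beta_1)\cong P(\beta)$.

By relation (2), there is a $*$-homomorphism
$$\Theta\colon\Mat_n(\bR[G])\to z\,\bR[\Gamma]\,z,\qquad (a_{ij})\mapsto\sum_{i,j}E_{ij}\Delta(a_{ij}).$$
In the standard representation associated to $\sigma$, it acts by applying $\sigma$ to each entry. Let $R_t$ be the block sum of $t/120$ copies of $R$, which is a $(t/10)\times t$ matrix, and define
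$$b=\begin{pmatrix}\Theta(\beta_1)+(1-z)\iota\\ R_t\end{pmatrix}.$$

Suppose that $b\xi=0$ in a unitary representation $\cH$. Multiplying the upper block by $1-z$ gives $\xi=z\xi$. By Lemma \ref{lem:small}, the lower block then gives $\xi\in(\cH_{st})^t$. On this space the upper block acts as $\beta_1$ does in an admissible representation, by Lemma \ref{lem:rigid}, and so $\xi=0$. Hence $b$ is a frame, of corank $\nu+t/10$.

Finally, $\rho(z)=1$ and $\rho(R_t)=0$. Thus $\rho(b)=\binom{\bar\beta_1}{0}$, and $P(\rho(b))\cong P(\beta)\oplus A^{t/10}$.
\end{proof}

\section{The proofs of the main results}\label{sec:main}

We write $\underline{\bR}^a$ for the trivial bundle of rank $a$. The vector bundles we need are supplied by the following lemma, which is proved in the Appendix.

\begin{lemma}\label{lem:bundle}
Let $p$ be an odd prime, let $j$ be an even integer with $4\leq j\leq p$, and let $q=2j+2p-3$. There is a stably trivial real vector bundle $\xi$ of rank $2j$ over $S^q$ with the following property. If $\xi\oplus\underline{\bR}^a\oplus\eta$ is a trivial bundle of rank at most $p$, then $\eta$ has rank at least $j$.
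\end{lemma}

\begin{proof}[The proof of Theorem C]
We first show that the excess is unbounded over $\CR(\Gamma)$. Fix $r$, and let $w$ be a large even integer. Then $q\equiv3\pmod4$, and $d=24nw^2=o(q)$ as $w\to\infty$. By the prime number theorem, there is a prime $p$ with $0.4q\leq p\leq0.45q$. The integer $j=(q+3)/2-p$ is even, and satisfies
$$0.05q\leq j\leq0.1q+2 .$$
Let $\xi$ be the bundle in Lemma \ref{lem:bundle}. Put $\nu=\lceil2j/d\rceil$ and $\xi_1=\xi\oplus\underline{\bR}^{\nu d-2j}$, and let $t$ be the least multiple of $120$ with $td>q$.

The bundle $\xi_1\oplus\underline{\bR}^{td}$ is stably trivial and has rank greater than $q$, so it is trivial. The inclusion of $\underline{\bR}^{td}$ is then a frame $\beta$ over $\Mat_d(C(S^q))$, of size $t$ and corank $\nu$. Its module corresponds to $\xi_1$ under Morita equivalence. Let $b$ and $\rho$ be given by Proposition \ref{prop:group}.

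Suppose that $\ex(P(b))\leq r$. Then $P(b)$ is a direct summand of a free module of rank $\nu+t/10+r$. Applying $\rho$, we see that $\xi_1\oplus\underline{\bR}^{td/10}$ has a complement of rank $rd$ in a trivial bundle of rank
$$(\nu+t/10+r)d\;\leq\;2j+d+\tfrac1{10}(q+120d)+rd\;\leq\;0.3q+o(q).$$
For large $w$, this rank is less than $p$, and $rd<j$. This contradicts Lemma \ref{lem:bundle}. Hence $\ex(P(b))>r$.

\smallskip
It remains to replace $\Gamma$ by a hyperbolic group. By Ollivier and Wise \cite[Theorem 1.1]{OW}, there is an exact sequence
$$1\to\Gamma_0\to\pi\to\Gamma\to1,$$
in which $\Gamma_0$ has property (T) and $\pi$ has a finite graphical $\frac16$ small cancellation presentation. Such a group is torsion-free and word hyperbolic, and is the fundamental group of a finite aspherical $2$-complex \cite{Oll}.

The projection onto the $\Gamma_0$-fixed vectors lies in $\CR(\pi)$, since property (T) makes it the spectral projection of a Laplacian at an isolated point. It is central because $\Gamma_0$ is normal, and it cuts out a direct factor isomorphic to $\CR(\Gamma)$. So $\CR(\pi)\to\CR(\Gamma)$ has a section, and every frame over $\CR(\Gamma)$ lifts to a frame over $\CR(\pi)$. The module of the lift has the same rank, and needs at least as many generators. Thus the excess is unbounded over $\CR(\pi)$. In particular $\pi$ maps onto the non-trivial group $\Gamma$ with a non-trivial Kazhdan kernel \cite{OW}, so it is not free, and $\gdim(\pi)=2$.
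\end{proof}

\begin{proof}[The proof of Theorem A]
Let $\pi$ be the group in Theorem C. Given $r$, choose a stably free $\CR(\pi)$-module $P$ with $\ex(P)>r+c(\pi)$, and apply Theorem B.
\end{proof}

\section{Appendix: Vector bundles over spheres}

We recall two classical results. By Bott \cite{Bott}, we have $\pi_{2i-2}U(i-1)\cong\bZ/(i-1)!$. Hence there is a map $\beta_i\colon S^{2i-1}\to U(i)$ whose projection to $S^{2i-1}=U(i)/U(i-1)$ has degree $(i-1)!$. By Serre \cite{Serre}, if $p$ is an odd prime and $j\geq2$, then $\pi_{2j+2p-4}(S^{2j-1})$ contains an element $\alpha$ of order $p$.

\begin{proof}[The proof of Lemma \ref{lem:bundle}]
All homotopy groups below are localized at $p$. A self-map of an odd sphere acts on these groups as multiplication by its degree. For $i\leq p$, the map $\beta_i$ therefore shows that $\pi_*U(i)\to\pi_*S^{2i-1}$ is surjective. It follows that
\begin{equation}\label{eq:inj}
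\pi_*U(i-1)\to\pi_*U(i)\quad\text{is injective for }i\leq p .
\end{equation}

Let $\xi$ be the underlying real bundle of the complex bundle over $S^q$ with clutching map $\gamma=\beta_j\circ\alpha\colon S^{q-1}\to U(j)$. It is stably trivial by Bott periodicity, since $q-1$ is even.

Suppose that $\xi\oplus\underline{\bR}^a\oplus\eta$ is trivial of rank $m\leq p$, and that $\eta$ has rank less than $j$. Then $\eta\otimes\bC$ has a clutching class $\gamma'$ which comes from $U(j-1)$. Complexifying, we get $\gamma+\bar\gamma+\gamma'=0$ in $\pi_{q-1}U(m)$, where the bar denotes complex conjugation. By \eqref{eq:inj}, the same equation holds in $\pi_{q-1}U(j)$.

Now project to $S^{2j-1}$. The class $\gamma'$ maps to zero, and $\gamma$ maps to $(j-1)!\,\alpha$. So does $\bar\gamma$, because conjugation on $S^{2j-1}\subset\bC^j$ has degree $(-1)^j=1$. We obtain $2(j-1)!\,\alpha=0$, which is impossible since $p$ is odd and $j\leq p$.
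\end{proof}

\end{document}
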